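\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\res}{res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Rq}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Inelasticity of $N$-soliton collisions for the cubic NLKG equation]{Inelasticity of collisions of any number of solitons for the cubic Klein-Gordon equation in dimension three}
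\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing cubic Klein-Gordon equation in $\RR^{1+3}$. We prove that a solution which converges to a sum of $N\ge2$ solitons with distinct velocities in one time direction cannot converge to a sum of solitons with distinct velocities in the other. There is no further condition on the numbers of incoming and outgoing solitons, on their velocities, positions or signs, or on the rate of convergence. The proof rests on a representation of multi-solitons as Laplace transforms, valid to every exponential order. This representation also shows that multi-solitons decay in space at the exponential rate of the ground state.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This article concerns the equation
\begin{gather}\tag{NLKG}\label{NLKG}
\Box u+u=u^3,\qquad \Box=\partial_t^2-\Delta,\qquad X=(t,x)\in\RR\times\RR^3 .
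\end{gather}
Solutions are real-valued, and $\vec u=(u,\partial_tu)$ is continuous in time with values in $H^1\times L^2$. The equation is invariant under translations and under the linear maps which preserve $\ps{X}{X'}=tt'-x\cdot x'$.

Let $Q$ be the ground state, that is, the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. A \emph{soliton} is a solution of the form
\[
Q_j(X)=\iota_jQ(d_j(X)),\qquad d_j(X)^2=\ps{X-X_j}{n_j}^2-\ps{X-X_j}{X-X_j}.
\]
Here $\iota_j=\pm1$, $X_j\in\RR^{1+3}$, and $n_j$ is a future-directed vector with $\ps{n_j}{n_j}=1$. We call $n_j$ the \emph{velocity} of the soliton and the line $X_j+\RR n_j$ its \emph{axis}. A solution $u$ is a \emph{multi-soliton at $+\infty$} if there are $N\ge1$ solitons with distinct velocities such that
\begin{equation}\label{def_multi}
\Big\|\vec u(t)-\sum_{j=1}^N\vec Q_j(t)\Big\|_{H^1\times L^2}\to0\qquad\text{as }t\to+\infty .
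\end{equation}
Multi-solitons at $-\infty$ are defined likewise.

In one time direction these solutions are well understood. C\^ote and Mu\~noz \cite{CM} constructed one for each choice of the parameters. Friederich \cite{Fr} constructed an $N$-parameter family, and showed that it contains every solution for which \eqref{def_multi} holds at a rate $t^{-\alpha}$ with $\alpha>3$. He conjectured that no rate is needed. For \eqref{NLKG}, this follows from the next result.

\begin{theorem}[Chen and Jendrej {\cite[Theorem 1.8]{CJ}}]\label{th_CJ}
If $u$ is a multi-soliton at $+\infty$, the norm in \eqref{def_multi} is $\mathrm O(e^{-ct})$ for some $c>0$. The same is true, for suitable $X_j$, if \eqref{def_multi} is only known to hold after time-dependent space translations of the $\vec Q_j(t)$ which keep their centers far apart.
\end{theorem}

It remains to understand what happens to these solutions in the other time direction. For integrable equations, solitons come out of a collision without losing energy, and multi-solitons at $+\infty$ are also multi-solitons at $-\infty$. For equations such as \eqref{NLKG}, every collision is expected to be \emph{inelastic}: no solution with two or more solitons should be a multi-soliton in both directions. Statements of this kind are a key step in proofs of soliton resolution for critical wave equations under symmetry assumptions \cite{DKM,JL}.

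For traveling solitons, inelasticity was first proved by Martel and Merle \cite{MM1}, for two solitons of very different sizes of the quartic Korteweg-de Vries equation. Mu\~noz \cite{Mu} treated other nonlinearities. For the quartic equation, the article \cite{MM2} covers an explicit range of speeds, and Liu and Yang \cite{LY} cover all speeds for two solitons. In higher dimension, Martel and Merle \cite{MM3,MM4} proved inelasticity for the energy-critical wave equation in $\RR^5$, under a non-vanishing condition on the parameters. Their argument uses the algebraic tail of the soliton and channels of energy, neither of which is available for \eqref{NLKG}.

\subsection{Main results}

We prove inelasticity for \eqref{NLKG}, for any number of solitons and all values of the parameters.

\begin{theorem}\label{th_main}
Let $u$ be a global solution of \eqref{NLKG} which is a multi-soliton at $+\infty$ with $N\ge2$ solitons. Then $u$ is not a multi-soliton at $-\infty$.
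\end{theorem}

The number of solitons at $-\infty$ and their parameters are not assumed to be related to those at $+\infty$. Thus solitons cannot cross, be deflected, merge or split without radiation, however large their impact parameters are. The theorem applies to every global member of the families of \cite{CM,Fr,CJ} with $N\ge2$. Reversing time and using Theorem \ref{th_CJ}, we can restate it as follows.

\begin{Cor}
Let $u$ be a global solution which is a multi-soliton at $-\infty$ with $N\ge2$. Assume that, as $t\to+\infty$, $\vec u(t)$ is the sum of a free Klein-Gordon wave, of translated solitons with distinct velocities and diverging mutual distances, and of a term tending to $0$ in $H^1\times L^2$. Then the free wave is not zero.
\end{Cor}

The main tool is a structure theorem for multi-solitons in one time direction. We state a simple version here; the precise one is Proposition \ref{prop_exp}.

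\begin{theorem}\label{th_laplace}
Let $u$ be a multi-soliton at $+\infty$ defined for $t\ge0$. Let $\omega\ne0$ be a vector of $\{t\ge0\}$ which is not parallel to any $n_j$. For every $L>0$, there is a compactly supported distribution $\mu$ on $\RR$ such that
\[
u(p\omega)=\int e^{-p\phi}\mu(d\phi)+\mathrm O(e^{-Lp})\qquad\text{as }p\to+\infty .
\]
Moreover, $|u(0,x)|\le C(1+|x|)^Ce^{-|x|}$ for some $C>0$.
\end{theorem}

For the Korteweg-de Vries and Schr\"odinger equations, the spatial decay of multi-solitons was studied by C\^ote and Friederich \cite{CF}, who obtained decay faster than any power outside the soliton region.

\begin{Rq}
Theorem \ref{th_main} gives no lower bound on the radiation. It does not describe the solution in the other time direction, where a multi-soliton may also blow up. The proof uses the polynomial form of the nonlinearity and the three-dimensional propagator. We do not treat other powers, excited states, or solitons with equal velocities.
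\end{Rq}

\subsection{Outline and organization of the article}

Let $(s,y)$ be the rest frame of one soliton. Near it, the tail of a second soliton looks like $s^{-1}e^{-\lambda s+\kappa\theta\cdot y}$, with $|\theta|=1$ and $\kappa^2=1+\lambda^2$. This is a plane wave with imaginary frequency, and it is scattered by the potential $3Q^2$. We show that in the absence of radiation, the scattering coefficients of high angular momentum would be real. A study of the radial equation shows that they are not. The idea of continuing a no-production identity to complex momenta goes back to Aks \cite{Aks} in quantum field theory.

The difficulty is to isolate the scattered wave. With many solitons in general position, it is exponentially smaller than an arbitrarily large number of other interaction terms, in the regions where it could be detected. We therefore make time imaginary. All exponentials then have comparable sizes, and the terms are ordered by their algebraic decay, for which only the first interactions count. This requires the solution to be a Laplace transform along a family of lines that fills space-time and follows each soliton. We prove this by induction on the exponential order, using the explicit field of a source carried by a line. The method borrows from Borel-Laplace techniques (see \cite{CT} for their use in evolution equations) and from exterior complex scaling \cite{Si}.

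Section 2 contains preliminary estimates. In Section 3 we introduce the lines and estimate the propagator. Section 4 establishes the expansion of a multi-soliton and Theorem \ref{th_laplace}. Theorem \ref{th_main} is proved in Section 5, with the help of a lemma on the radial equation which is proved in the appendix.

\section{Notations and preliminary estimates}

We write $\cL\mu(p)=\int e^{-p\phi}\mu(d\phi)$, also when $\mu$ is a distribution. We denote by $|X|$ the Euclidean norm and by $J_0$ the Bessel function.

\subsection{The ground state}

Put $V=3Q^2$ and $\cH=-\Delta+1-V$. We recall (see \cite{NS}) that $\cH$ has exactly one negative eigenvalue $-\nu^2$, with $\nu>0$. It is simple, with a positive radial eigenfunction $Y$ normalized in $L^2$, and $\cH\ge0$ on $Y^\perp$. Also $Q(r)\sim K(r):=qe^{-r}/r$ as $r\to\infty$, for some $q>0$.

\begin{Lem}\label{lem_Q}
There are $R_0>1$ and a real function $\mu_1$ supported in $[3,\infty)$ such that $rQ(r)=\cL\mu_Q(r)$ for $r\ge R_0$, where $\mu_Q=q\delta_1+\mu_1$. Moreover $\mu_1$, $\mu_1'$ and $\mu_1''+\frac{q^3}8\delta_3$ belong to $L^1(e^{-(R_0-1)\phi}d\phi)$.
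\end{Lem}

\begin{proof}
The function $rQ$ is the only solution of $f''-f=-f^3/r^2$ equivalent to $qe^{-r}$. For $f=\cL\mu_Q$ the equation reads
\[
\mu_1=-(\phi^2-1)^{-1}\big(\phi_+*\mu_Q*\mu_Q*\mu_Q\big).
\]
For $R_0$ large, the right-hand side is a contraction on the functions supported in $[3,\infty)$ whose norm in $L^1(e^{-(R_0-1)\phi}d\phi)$ is at most $1$. Differentiating the equation twice gives the last statement.
\end{proof}

Hence $Q$ extends holomorphically to $\re r\ge R_0$. On vertical lines, $Q-K$ and its derivative are of the form $Ce^{-3r}r^{-3}+\mathrm o(|r|^{-3})$. Finally,
\begin{equation}\label{Vtilde}
V=\cL\tilde V,\qquad\text{with }\tilde V\text{ continuous and }\tilde V(\phi)=3q^2(\phi-2)_+\text{ for }\phi\le4 .
\end{equation}

\subsection{The advanced propagator}

If $g$ decays exponentially as $t\to+\infty$, the only exponentially decaying solution of $(\Box+1)f=g$ is
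\[
Gg(X)=\int_{t'>0}E(X')g(X+X')\,dX',\qquad E(X')=\frac1{2\pi}\frac{d}{d\varsigma}\Big[\one_{\varsigma>0}J_0(\sqrt\varsigma)\Big]_{\varsigma=\ps{X'}{X'}} .
\]
The measure $E$ is the Kirchhoff kernel plus a bounded function on the future cone. Therefore
\begin{equation}\label{G_infty}
\|Gg(t)\|_{L^\infty}\lesssim\int_t^\infty(1+t'-t)^3\|g(t')\|_{L^\infty}\,dt' .
\end{equation}
The traces of $f\in H^1$ on spheres are bounded in $L^2$ and $L^4$, uniformly in the radius. It follows that for $L>0$,
\begin{equation}\label{G_H1}
|g|\lesssim|f|+|f|^3\ \text{ and }\ \|f(t)\|_{H^1}\lesssim e^{-Lt}\quad\Longrightarrow\quad\|Gg(t)\|_{L^\infty}\lesssim e^{-Lt}.
\end{equation}

Consider a source $e^{-\phi s}ds$ carried by a line with Minkowski arclength $s$. Let $s(X)$ be the parameter of the orthogonal projection of $X$ on the line. If the line is timelike and $d$ is the distance from $X$ to it in its rest frame, the field of this source is
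\begin{equation}\label{timelike}
\frac{e^{-\phi s(X)-d\sqrt{\phi^2+1}}}{4\pi d}\qquad(\phi>0).
\end{equation}
If the line is spacelike and meets the future of $X$ along a segment of length $2d$, the field is
\begin{equation}\label{spacelike}
\frac{e^{-\phi s(X)}\cosh\big(d\sqrt{\phi^2-1}\big)}{2\pi d}\qquad(\phi>1).
\end{equation}
These formulas follow by differentiating in $d$ the classical integrals
\[
\int_d^\infty J_0\big(\sqrt{s^2-d^2}\big)e^{-\phi s}ds=\frac{e^{-d\sqrt{\phi^2+1}}}{\sqrt{\phi^2+1}},\qquad
\int_{-d}^dJ_0\big(\sqrt{d^2-s^2}\big)e^{-\phi s}ds=\frac{2\sinh(d\sqrt{\phi^2-1})}{\sqrt{\phi^2-1}} .
\]
Rescaling the first one gives, for $\kappa,I\ge0$ and $P>0$,
\begin{equation}\label{bessel}
\frac{e^{-\kappa\sqrt{P^2+I^2}}}{\sqrt{P^2+I^2}}=\int_0^\infty e^{-(\kappa+m)P}J_0\big(I\sqrt{m(m+2\kappa)}\big)\,dm .
\end{equation}

\subsection{Pointwise decay of the remainder}

Until the end of Section 4, $u$ is a multi-soliton at $+\infty$ defined for $t\ge0$. Put
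\[
S=\sum_jQ_j,\qquad V_j=3Q_j^2,\qquad W=u-S,\qquad g_0=S^3-\sum_jQ_j^3 .
\]
By Theorem \ref{th_CJ},
\begin{equation}\label{eq_W}
W=G\big(g_0+3S^2W+3SW^2+W^3\big).
\end{equation}

\begin{Lem}\label{lem_point}
The function $W$ is continuous, and $|W(X)|\lesssim e^{-c|X|}$ on $\{t\ge0\}$ for some $c>0$.
\end{Lem}

\begin{proof}
Since the velocities are distinct, $|g_0|\lesssim e^{-c|X|}$. Then \eqref{G_infty} and \eqref{G_H1} give $\|W(t)\|_{L^\infty}\lesssim e^{-ct}$. The source in \eqref{eq_W} is therefore in $H^1$, with exponentially decaying norm, and $W$ is continuous in time with values in $H^2$. After decreasing $c$, we also have $S^2|W|\lesssim e^{-c|X|}$.

The set $\{t+|x|\ge M\}$ contains the future of each of its points. If $m(t)$ is the supremum of $|W(t,\cdot)|$ on this set, we get
\[
m(t)\lesssim e^{-cM/4}+\int_t^\infty(1+t')^3e^{-2ct'}m(t')\,dt' ,
\]
and Gr\"onwall's lemma concludes.
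\end{proof}

\section{Laplace transforms along a family of lines}

\subsection{The lines}

We allow the list of the $n_j$ to contain finitely many additional velocities, for which $Q_j=0$. For each $j$, we use linear coordinates $(s,y)$ in which $n_j=(1,0)$. The axis of $Q_j$ is then $y=y_j$. On $\{t\ge0\}$ define
\[
\rho(X)=\max\Big\{\min_j\ps{X}{n_j},\ c_*(t+|x|)\Big\},
\]
with $c_*>0$ so small that $\rho(X)=\ps{X}{n_j}$ near each $n_j$. The function $\rho$ is homogeneous and comparable to $|X|$, and it does not decrease along future causal directions. We write $f=O_L$ if, for every $L'<L$, we have $|f|\lesssim e^{-L'\rho}$ for large $\rho$.

We fix, in this order, a large number $L_*$, small numbers $\beta_0$ and $\epsilon_0$, and a large number $R$. Put $T=R/\beta_0$. The \emph{zone} of $n_j$ is
\[
\cZ_j=\{s\ge T,\ |y|\le\beta_0s\}.
\]
Up to a bounded set and a null set, $\{t\ge0\}$ is the disjoint union of half-lines $\sigma=\{\zeta+p\omega,\ p>0\}$ of three kinds.
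\begin{itemize}
\item The \emph{core} of $\cZ_j$ consists of the lines $s=T+p$, $y$ constant, with $|y|<R$. We put $d\sigma=dy$, $J=1$ and $\beta=0$.
\item The \emph{fan} of $\cZ_j$ consists of the lines $s=T+p$, $y=(R+\beta p)\theta$, with $0<\beta<\beta_0$ and $\theta\in\mathbb S^2$. We put $d\sigma=d\beta\,d\theta$ and $J=p(R+\beta p)^2$.
\item The \emph{rays} are the lines $X=p\omega$, with $\rho(\omega)=1$, which meet no zone. We put $J=p^3$ and $\beta=1$. Here $d\sigma$ is comparable to the usual measure on directions.
\end{itemize}
In each case $dX=J\,dp\,d\sigma$. Some rays are spacelike, and we set $\fm_\sigma=\sqrt{\max(0,-\ps\omega\omega)}$.

From now on, $c$ and $\delta$ denote small positive numbers which do not depend on $\epsilon_0$ or $R$. The letter $\epsilon$ denotes numbers between $\epsilon_0$ and $C\epsilon_0$, with $C$ independent of $\epsilon_0$ and $R$. All three may change from one occurrence to the next. They change only finitely many times, so we can choose $\epsilon_0$ to have $\epsilon\ll\delta$ throughout. Implicit constants may depend on $R$, except in estimates where $R$ is displayed.

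\subsection{The function classes}

Let $P_\tau$, $\tau=1,2,4,\dots$, be the Littlewood-Paley projections in the variable $\phi\in\RR$. Let $B^a$ be the Besov space with norm $\sup_\tau\tau^a\|P_\tau\mu\|_{L^1}$. On each line we use the weight
\[
\Lambda=1+\beta\tau .
\]
It represents the distance to the nearest axis at the imaginary time $p=i\tau$.

For $L<L_*$, we say that $f\in\cS_L(a,b)$ if there are real distributions $\mu_\sigma$, supported in $[0,L_*+1]$ and measurable in $\sigma$, such that uniformly in $\sigma$
\begin{equation}\label{class}
f(\zeta+p\omega)=\cL\mu_\sigma(p)+O_L,\qquad\|P_\tau\mu_\sigma\|_{L^1}\le C\tau^{-a}\Lambda^{-b}.
\end{equation}
We call $L$ the \emph{depth} and $C$ the \emph{norm}. We omit $L$ when it is arbitrary or clear from the context. The exponents $a,b$ stay in a bounded set. We use the following standard facts.

\begin{enumerate}
\item Multiplication of $\mu_\sigma$ by a smooth function and push-forward by a diffeomorphism preserve the bound in \eqref{class}. Indeed, such an operator $\mathcal T$ satisfies $\|P_\tau\mathcal TP_{\tau'}\|_{L^1\to L^1}\lesssim(\tau/\tau'+\tau'/\tau)^{-n}$, with a constant controlled by finitely many derivatives.
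\item If $\supp\mu_\sigma\subset[\phi_0,\infty)$, then $|\cL\mu_\sigma(p)|\lesssim|p|^Ce^{-\phi_0\re p}$ for $\re p\ge1$. Conversely, $\cL\mu_\sigma=O_L$ implies $\supp\mu_\sigma\subset[L,\infty)$, by the Phragm\'en-Lindel\"of and Paley-Wiener theorems. Thus $f$ determines $\mu_\sigma$ on $\{\phi<L\}$, and we may cut off $\mu_\sigma$ above $L$. We often do so without mention.
\item On a fixed vertical line, $|\cL\mu_\sigma(p_0+i\xi)|\lesssim\tau^{-a}\Lambda^{-b}$ with $\tau=1+|\xi|$.
\item Products correspond to convolutions, so $\cS_L(a,b)\,\cS_L(a',b')\subset\cS_L(a+a',b+b')$. If both factors are $O_c$ with $c\le L$, the depth of the product is $L+c$.
\item Since $\Lambda\le2\tau$, we have $\cS(a+a',b)\subset\cS(a,b+a')$ for $a'\ge0$.
\end{enumerate}

We say that $f$ is \emph{admissible} if $\supp\mu_\sigma\subset[\fm_\sigma,\infty)$. We say that it is a \emph{source} if $\supp\mu_\sigma\subset[\max(c,3\fm_\sigma),\infty)$. A product of three admissible functions which is $O_c$ is a source.

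Put $K_j=\iota_jK(d_j)$ and $v_j(\omega)=(\ps\omega{n_j}^2-\ps\omega\omega)^{1/2}$.

\begin{Lem}\label{lem_sol}
The soliton $Q_j$ is admissible and belongs to $\cS(0,1)$. On the fan of $\cZ_j$ its norm is $\mathrm O(e^{-R})$, and outside $\cZ_j$ it belongs to $\cS(1,0)$. Outside the core of $\cZ_j$, the same holds for $K_j$ and $d_j^2(Q_j-K_j)$, and the functions $1/d_j$, $\partial d_j-\partial v_j(\omega)$ and $\partial^2d_j$ belong to $\cS(0,1)$.
\end{Lem}

\begin{proof}
On the core, $Q_j$ does not depend on $p$. On any other line, $d_j^2=P^2+I^2$ with $P=A+v_j(\omega)p$. By Lemma \ref{lem_Q} and \eqref{bessel},
\[
Q(d_j)=\int_1^\infty e^{-mP}k(m)\,dm,\qquad k(m)=\int_{\phi\le m}J_0\big(I\sqrt{m^2-\phi^2}\big)\mu_Q(d\phi).
\]
Both $k$ and $k'$ are measures of finite mass against $e^{-R_0m}$. On the fan, $v_j=\beta$, $A\ge R-|y_j|$ and $I\le|y_j|$. Hence $Q_j$ and $\beta pQ_j$ are Laplace transforms of measures of mass $\mathrm O(e^{-R})$. Outside $\cZ_j$ we have $v_j\ge\max(c,\fm_\sigma)$, and only bounded values of $m$ matter.

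The same argument applies with $q\delta_1$ or $\mu_1''$ in place of $\mu_Q$. The last three functions are convergent power series in $1/P$ without constant term, so they have a similar representation.
\end{proof}

\subsection{Action of the propagator}

We split $G=G_{\rm loc}+G_{\rm far}$, where $G_{\rm loc}\,g=\sum_j\one_{\cZ_j}G(\one_{\cZ_j}g)$.

\begin{proposition}\label{prop_G}
Let $0<b<1$, $L\ge c$, and let $g\in\cS_L(a,b+2)$ be a source.
\begin{enumerate}
\item[(i)] $G_{\rm loc}\,g\in\cS_L(a,b)$, and its norm is at most $C_bR^C$ times that of $g$.
\item[(ii)] $G_{\rm far}\,g$ is admissible. It belongs to $\cS_L(1-\epsilon,0)$ if $a+b\ge1-\epsilon$, and to $\cS_L(1+\delta,0)$ if $a+b\ge1+\delta$.
\item[(iii)] If $g$ is supported in one zone, then \emph{(ii)} holds on the other zones with depth $L+c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\rho$ does not decrease towards the future, $G$ preserves $O_L$. If $X\in\cZ_j$ and $X'\in\cZ_l$ is in its future, with $l\ne j$, then
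\[
\rho(X')=\ps{X'}{n_l}\ge\ps{X}{n_l}\ge(1+c)\rho(X).
\]
This takes care of the remainder in \eqref{class} and explains (iii). We may thus assume that $g$ is an exact Laplace transform.

We use primes for source lines. Then $Gg$ is the integral in $d\sigma'$ of the fields of the lines $\sigma'$, with densities $Jg=\cL\mu$. If $g$ has norm $1$, then
\begin{equation}\label{density}
\|P_\tau\mu\|_{L^1}\lesssim R^2\tau^{1-a}\Lambda'^{-b}\ \text{ on fans and rays},\qquad\|P_\tau\mu\|_{L^1}\lesssim\tau^{-a}\ \text{ on cores}.
\end{equation}
For a target line $\sigma$, put $v^2=\ps\omega{\omega'}^2-\ps\omega\omega\ps{\omega'}{\omega'}$.

\smallskip
\emph{Step 1: timelike source lines.} Assume $\ps{\omega'}{\omega'}\ge c$. After a harmless dilation of $\phi$, we take $\omega'$ of unit length. On $\sigma$, the quantities in \eqref{timelike} are $s=s_0+p\ps\omega{\omega'}$ and $d^2=(A+vp)^2+I^2$, where
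\[
s_0=\ps{\zeta-\zeta'}{\omega'},\qquad Av=s_0\ps\omega{\omega'}-\ps{\zeta-\zeta'}\omega .
\]
If $v=0$, we take $A=d$ and $I=0$. Let $\kappa=\sqrt{1+\phi^2}$. By \eqref{bessel}, the field is $\cL(\mathcal T\mu)/4\pi$, with
\begin{equation}\label{T}
\mathcal T\mu=\int_0^\infty\delta_{vm}*\Theta_*(k_m\mu)\,dm,\qquad
v\,\partial_\phi\mathcal T\mu=\Theta_*(k_0\mu)+\int_0^\infty\delta_{vm}*\Theta_*(\partial_mk_m\,\mu)\,dm,
\end{equation}
\[
\Theta(\phi)=\phi\ps\omega{\omega'}+\kappa v,\qquad k_m(\phi)=e^{-\phi s_0-(\kappa+m)A}J_0\big(I\sqrt{m(m+2\kappa)}\big).
\]

\smallskip
\emph{Step 2: two lines in the same zone.} Write $\zeta=(T,y)$, $\zeta'=(T,y')$ and $D=|y-y'|$. If $\beta>0$, then $|y|=R\ge|y'|$, so that $y\cdot(y-y')\ge D^2/2$. Hence
\[
-\ps{\zeta-\zeta'}\omega\ge\beta D^2/(2R),\qquad\text{and likewise}\qquad s_0\ge\beta'D^2/(2R).
\]
Since $v$ is comparable to $|\beta y-\beta'y'|/R$, we obtain
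\[
A\gtrsim D^2/R,\qquad A+I\lesssim D,\qquad v\gtrsim|\beta-\beta'|+(\beta+\beta')D/R .
\]
The map $\Theta$ is a diffeomorphism with uniform bounds. The $n$-th derivative of $J_0(\sqrt\varsigma)$ is $\mathrm O((1+\varsigma)^{-n/2})$. Therefore, in every $C^n$ norm in $\phi$,
\[
\|k_m\|\lesssim R^Ce^{-mA},\qquad\|\partial_mk_m\|\lesssim R^CDe^{-mA}.
\]
The first formula in \eqref{T} multiplies the bound on $\|P_\tau\mu\|_{L^1}$ by $R^C/A$. The second multiplies it by $R^CD/(Av\tau)$, once $\mathcal T\mu$ is cut off above $L_*$. So the bound is multiplied by at most
\begin{equation}\label{kernel}
\frac{CR^C}{D\big(D(\Lambda+\Lambda')+|\Lambda-\Lambda'|\big)}\le\frac{CR^C}{D^{3/2}(\Lambda+\Lambda')^{1/2}|\Lambda-\Lambda'|^{1/2}} .
\end{equation}
For sources in the core, we use the left-hand side and $\int D^{-2}dy'\lesssim R$. For sources in the fan, we use the right-hand side, the relation $d\beta'=d\Lambda'/\tau$, and
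\[
\int_{\mathbb S^2}D^{-3/2}d\theta'\lesssim1,\qquad\int_1^\infty\frac{\Lambda'^{-b}\,d\Lambda'}{(\Lambda+\Lambda')^{1/2}|\Lambda-\Lambda'|^{1/2}}\le C_b\Lambda^{-b}.
\]
Together with \eqref{density}, this proves (i).

\smallskip
\emph{Step 3: the other pairs of lines.} Since $g=O_c$, we can discard all source lines which meet the future of $X\in\sigma$ only where $\rho\ge C\rho(X)$, with $C=L_*/c$.

Assume first that one of the two lines lies in a zone. The remaining source lines then satisfy $\ps{\omega'}{\omega'}\ge c$, because $\ps{X'}{X'}\ge\ps XX$ in the future of a point $X$ of a zone. So Step 1 applies. We claim that $|A|+I\lesssim v$. This is clear when $v\ge c$. Otherwise, one line is a ray and the other is a fan line with $\beta$ close to $\beta_0$. The extension of the fan line passes at distance $T(\beta_0-\beta)\lesssim v$ from the origin, which proves the claim. Thus $\|\partial_mk_m\|\lesssim ve^{Cvm}$, and only $m\lesssim1/v$ matters in \eqref{T}. Hence, modulo $O_{L_*}$, the field times $vp$ is the Laplace transform of a bounded superposition of right translates of distributions $\Theta_*(k\mu)$, with $k$ smooth.

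Assume now that both lines are rays, and neglect the null directions $\omega'$. The source ray enters the future of $\omega$ at a point $\varrho_+\omega'$ with $1\le\varrho_+\le C$. If it is spacelike, it leaves at a point $\varrho_-\omega'$. By \eqref{timelike} and \eqref{spacelike}, the field times $4\pi vp$ is $\sum_\pm\cL((\Theta_\pm)_*\mu)$, with one term for each of these points, where
\[
\varrho_\pm=\frac{\ps\omega{\omega'}\pm v}{\ps{\omega'}{\omega'}},\qquad
\Theta_\pm(\phi)=\varrho_\pm\phi\pm\frac{v}{\phi+\sqrt{\phi^2+\ps{\omega'}{\omega'}}} .
\]
When $\varrho_-$ is large, the second term is $O_{L_*}$ and we drop it.

In all cases, $\Theta(\phi)>0$ is the Minkowski product of $\omega$ with a unit spacelike vector of the Lorentzian plane spanned by $\omega$ and $\omega'$. Hence $\Theta\ge\fm_\sigma$, which gives admissibility.

Finally, on the lines that we have kept,
\begin{equation}\label{vint}
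\sup_\sigma\int v^{-5/4}\,d\sigma'<\infty .
\end{equation}
If one line lies in a zone, this follows from $v\gtrsim|\omega-\omega'|$. For two rays, use the null vector $X'=\varrho_+\omega'-\omega=(|x'|,x')$ as variable. Then $d\sigma'/v$ is comparable to $dx'/|x'|$, and $\varrho_+v=\ps\omega{X'}$. The function $|\ps\omega{X'}|^{-1/4}/|x'|$ is locally integrable, uniformly in $\omega$.

\smallskip
\emph{Step 4: push-forwards.} The maps $\Theta$ of Step 3 may have critical points. They are analytic near $\supp\mu$, by the definition of a source. They belong to a compact family of non-constant functions which does not depend on $R$. Hence $|\{|\Theta'|\le\eta\}|\lesssim\eta^c$ for $0<\eta<1$.

By duality with H\"older functions, $\Theta_*$ maps $B^{-\epsilon}$ into $B^{-2\epsilon}$. Now let $\mu\in B^\delta$. Mollify it at scale $\eta$, and cut it off smoothly where $|\Theta'|\le\eta^C$. This writes $\Theta_*\mu$ as a measure of mass $\mathrm O(\eta^\delta)$ plus a function of norm $\mathrm O(\eta^{-C'})$ in $W^{1,1}$. Since $\eta$ is arbitrary, $\Theta_*\mu\in B^\delta$ with a smaller $\delta$.

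By \eqref{density}, the norm of $\mu$ in $B^{a+b-1}$ is bounded on cores and rays, and is $\mathrm O(\beta'^{-b})$ on fans. Moreover $v\ge c$ when $\beta'\le\beta_0/2$. We integrate in $\sigma'$ using \eqref{vint}, and divide by $p$. This gives (ii).
\end{proof}

\subsection{Two consequences}

On a zone $\cZ_j$, let $V_c$ and $V_f$ be the restrictions of $V_j$ to the core and to the fan.

\begin{Lem}\label{lem_R}
If $R$ is large enough, the operator $\cR=(1-GV_f)^{-1}$ is well defined on the functions on $\cZ_j$ which are $O_c$. Among these, it preserves $O_L$ and $\cS_L(a,b)$, for $c\le L<L_*$ and $\epsilon_0\le b\le1-\epsilon_0$.
\end{Lem}

\begin{proof}
By \eqref{G_infty}, $GV_f$ has norm $\mathrm O(e^{-2R})$ on $e^{-L's}L^\infty$ for every $L'\ge c/2$. This defines $\cR$ and shows that it preserves $O_L$.

By Lemma \ref{lem_sol} and Proposition \ref{prop_G}(i), $GV_f$ induces an operator of norm $\mathrm O(R^Ce^{-2R})$ on the families $(\mu_\sigma)$ which satisfy the bound in \eqref{class} and are supported in $[c,L_*+1]$. Its Neumann series gives an exact Laplace transform which solves $f=GV_ff+h$ up to an error $O_L$. By the first part, this function differs from $\cR h$ by $O_L$.
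\end{proof}

The term $g_0$ lies in $\cS(1,2)$, which is the endpoint $b=0$ excluded from Proposition \ref{prop_G}. Its explicit form gives a gain.

\begin{Lem}\label{lem_born}
The function $Gg_0$ is admissible and belongs to $\cS(1-\epsilon,\delta)$.
\end{Lem}

\begin{proof}
The function $g_0$ is a sum of products $Q_iQ_jQ_l$ whose indices are not all equal. Sources in $\cS(1,3)$ are covered by Proposition \ref{prop_G}. By Lemma \ref{lem_sol}, we may therefore replace such a product by the function $F$ equal to $K_iK_jK_l$ on fans and rays, and to $0$ on cores.

Let $k(\omega)$ be the Minkowski gradient of $v_i+v_j+v_l$, and put $\Pi=1+\ps kk$. The function $\Pi$ is analytic in the direction $\omega$ away from the velocities. On each fan it is analytic in $(\beta,\theta)$ up to $\beta=0$. On the fan of $\cZ_j$, $\Pi(0,\theta)$ is an affine function of $\theta$. It is constant only if the three velocities are distinct and $n_j$ lies between the other two. This cannot hold for all three indices, so $\Pi\not\equiv0$.

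On each fan, and on the set of rays, multiply $\Pi$ by an analytic function vanishing exactly on the interface $\beta=\beta_0$. Let $(\chi_\eta)$, with $\eta\lesssim1$ dyadic, be a smooth partition of unity localizing the modulus of this product at size $\eta$. By the {\L}ojasiewicz inequality, $\supp\chi_\eta$ has measure $\mathrm O(\eta^c)$. We prove two bounds.

\smallskip
\emph{The norm of $G(\chi_\eta F)$ in $\cS(1-\epsilon,0)$ is $\mathrm O(\eta^c)$.} We have $JF\in\cS(0,0)$. For $G_{\rm far}$, the claim follows from \eqref{vint} and H\"older's inequality. For $G_{\rm loc}$ we use \eqref{kernel}, noting that $D^{-3/2}$ is bounded in $L^{5/4}(d\theta')$.

Suppose that two of the indices are equal to that of the zone and that $\beta'\le\beta_0/2$. Then $\Pi(\beta',\cdot)$ is close to a non-constant affine function. So for each $\beta'$, the support has measure $\mathrm O(\eta^c)$ in $\theta'$, and the integral of \eqref{kernel} is $\mathrm O(\eta^c\tau^{-1}\log2\tau)$. In the other cases, the bound on $JF$ has an extra factor $\Lambda'/\tau$. The integrand is then at most $\tau^{-1}D^{-3/2}|\beta-\beta'|^{-1/2}$, and H\"older's inequality applies in $(\beta',\theta')$.

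\smallskip
\emph{The norm of $G(\chi_\eta F)$ in $\cS(1,\delta)$ is $\mathrm O(\eta^{-C})$.} Put $F^\sharp=\chi_\eta F/\Pi$ on rays, and $F^\sharp=(1-R/|y|)^2\chi_\eta F/\Pi$ on fans. Extended by zero, $F^\sharp$ is $C^1$. The first and second space-time derivatives of $\beta$, of $\theta$ and of $X/|X|$ lie in $\cS(0,1)$. With Lemma \ref{lem_sol}, this gives
\[
(\Box+1)F^\sharp=\chi_\eta F+\mathcal E,
\]
where $\mathcal E$ is a source in $\cS(1,3)$ of norm $\mathrm O(\eta^{-C})$. Thus $G(\chi_\eta F)=F^\sharp-G\mathcal E$, and Proposition \ref{prop_G} applies.

\smallskip
A suitable geometric mean of the two bounds is $\eta^{c/2}\tau^{-1+\epsilon}\Lambda^{-\delta}$, with a smaller $\delta$. It remains to sum over $\eta$.
\end{proof}

\section{Expansion of a multi-soliton to every exponential order}

By Lemma \ref{lem_point}, there is $c_1\in(0,\nu/2)$, independent of $\beta_0$, such that $W=O_{c_1}$, and $Q_l=O_{c_1}$ on $\cZ_j$ for $l\ne j$. We assume $L_*>\nu+2$. For $\gamma\in\{0,\frac12,1\}$, put
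\[
\cX^\gamma_L=\cS_L(1-\epsilon,\delta)+\cS_L(\gamma-\epsilon,1-\epsilon),
\]
where both terms are required to be admissible. The second term accounts for the unstable modes. Note that
\begin{equation}\label{incl}
\cX^1\subset\cS(1-\epsilon,\delta),\qquad\cX^{1/2}\subset\cS(\tfrac12-\epsilon,\tfrac12+\delta),\qquad Q_j\in\cX^0\subset\cS(-\epsilon,1-\epsilon).
\end{equation}

\begin{proposition}\label{prop_exp}
The following assertions hold.
\begin{enumerate}
\item[(i)] $W\in\cX^1_L$ for some $L>\nu-c_1/2$.
\item[(ii)] $W\in\cX^0_{L_*-1}$. If $\mu^j$ is the distribution representing $W$ on the axis of $Q_j$, then $(\phi-\nu)\mu^j\in B^{1-\epsilon}$ near $\nu$.
\item[(iii)] Assume that $\mu^j\in B^{1/2-\epsilon}$ near $\nu$ for every soliton. Then $W\in\cX^{1/2}_{L_*-1}$. Moreover, on a zone for which $y_j=0$, the term in $\cS(\frac12-\epsilon,1-\epsilon)$ can be chosen radial in $y$.
\end{enumerate}
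\end{proposition}

\begin{proof}
We start from $W\in\cX^1_{c_1}$, with $\mu_\sigma=0$. We increase the depth by steps of size at most $c$, avoiding the value $\nu$. The number of steps does not depend on $\epsilon_0$ or $R$. Assume that $W\in\cX^\gamma_L$, and let $L'\le L+c$ be the next depth. After a cut-off, both components of $W$ are $O_{c_1/2}$.

\smallskip
\emph{Step 1: the terms which gain depth.} We rewrite \eqref{eq_W} as
\begin{equation}\label{eq_W2}
W=G\Big(g_0+g_1+\sum_jV_j\one_{\cZ_j}W\Big),\qquad g_1=\Big(3S^2-\sum_jV_j\one_{\cZ_j}\Big)W+3SW^2+W^3 .
\end{equation}
Each term of $g_1$ has two factors which are $O_c$. Hence $g_1$ is a sum of sources in $\cS_{L'}(1-\epsilon,2+\delta)$ and $\cS_{L'}(\gamma-\epsilon,3-\epsilon)$. By Proposition \ref{prop_G} and Lemma \ref{lem_born}, $G(g_0+g_1)\in\cX^\gamma_{L'}$.

Fix a zone $\cZ=\cZ_j$ and write $V=V_j$. On $\cZ$, decompose $W=W_0+W_1$, where $W_0=\cL\mu_\sigma$ and $W_1=O_L$. Then
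\[
W_1=G(V\one_\cZ W_1)+h,\qquad h=G(g_0+g_1)+\sum_{l\ne j}G(V_l\one_{\cZ_l}W)+G(V\one_\cZ W_0)-W_0 .
\]
The first relation shows that $h=O_L$. The second, with Proposition \ref{prop_G}(iii), shows that $h\in\cX^\gamma_{L'}$. If $Q_j=0$, we have $W_1=h$ and go to Step 3. Otherwise, $h_1=\cR h$ has the same two properties by Lemma \ref{lem_R}, and
\begin{equation}\label{eq_W1}
W_1=h_1+\cR G(V_cW_1).
\end{equation}

\smallskip
\emph{Step 2: the core.} The function $Z=W_1-h_1$ satisfies $Z=G(V\one_\cZ Z+V_ch_1)$. We use this formula to extend it to all $y\in\RR^3$, for large $s$. In this step, $O_L$ refers to decay in $s$, and $\cH$, $Y$ are centered at $y_j$. Then $Z$ is $O_L$ in $L^\infty$ and in the energy norm, and
\[
(\partial_s^2+\cH)Z=V_ch_1-V\one_{\cZ^c}Z=\cL f+F .
\]
Here $F$ is $O_{L'}$ in $L^2\cap L^\infty$, because $V\lesssim e^{-2\beta_0s}$ outside $\cZ$. The distribution $f(\phi,y)$ vanishes for $|y|>R$, and is bounded in $B^{\gamma-\epsilon}$ uniformly in $y$. We cut off each of its two components to a small neighborhood of $[L,L']$. Define
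\[
\tilde Z=(\cH+\phi^2)^{-1}\big(f-(f,Y)_{L^2}Y\big)+\alpha(\phi)Y,\qquad(\phi^2-\nu^2)\alpha=(f,Y)_{L^2}.
\]
For $\phi>0$, the resolvent on $Y^\perp$ is a smooth family of operators from $L^2$ to $H^2\subset L^\infty$. Its kernel is therefore smooth in $\phi$ with values in $L^2(dy')$, uniformly in $y$. So the first term of $\tilde Z$ is bounded in $B^{\gamma-\epsilon}$, uniformly in $y$.

If $\nu\notin[L,L']$, we divide by $\phi^2-\nu^2$ and get $\alpha\in B^{\gamma-\epsilon}$. If $L<\nu<L'$, we will have $\gamma=1$. We then put $f_1=(f,Y)_{L^2}/(\phi+\nu)$ and
\[
\alpha=-\partial_\phi\int_0^1(D_t)_*f_1\,dt,\qquad D_t(\phi)=\nu+t(\phi-\nu).
\]
This solves $(\phi-\nu)\alpha=f_1$. Since $(D_t)_*$ has norm $\mathrm O(t^{-1+\epsilon})$ on $B^{1-\epsilon}$, we have $\alpha\in B^{-\epsilon}$.

The difference $Z'=Z-\cL\tilde Z$ decays exponentially and solves $(\partial_s^2+\cH)Z'=F$. The flow on $Y^\perp$ grows at most linearly. Hence $Z'=Ce^{-\nu s}Y+O_{L'}$ in the energy norm. If $\nu<L$, then $C=0$. If $\nu>L'$, the first term is itself $O_{L'}$. If $L<\nu<L'$, we remove it by adding a multiple of $\delta_\nu$ to $\alpha$. Finally $Z'=G(VZ'+F)$, so $Z'$ is $O_{L'}$ in $L^\infty$, by \eqref{G_infty} and \eqref{G_H1}. We have shown that $W_1=h_1+\cL\tilde Z+O_{L'}$ on the core.

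\smallskip
\emph{Step 3: fans and rays.} The function $W$ is now represented to depth $L'$ on all cores. Formula \eqref{eq_W1} extends the representation to the fans, and then \eqref{eq_W2} extends it to the rays. By Proposition \ref{prop_G} and Lemma \ref{lem_R}, we obtain $W\in\cX^{\gamma'}_{L'}$, provided that $\gamma'\le\gamma$ and $\alpha\in B^{\gamma'-\epsilon}$ for every soliton.

\smallskip
\emph{Step 4: conclusion.} The value $\gamma=1$ is preserved as long as $L'<\nu$, which gives (i). At the step which crosses $\nu$ we get $\gamma=0$, and $\mu^j-\alpha Y(y_j)\in B^{1-\epsilon}$ near $\nu$. The later steps preserve $\gamma$. This gives (ii).

Under the assumption of (iii), we have $\alpha\in B^{1/2-\epsilon}$ at the crossing, and we continue from there with $\gamma=\frac12$. On $\cZ_j$ we have $3S^2-V_j\in\cS(1,1)$, so $g_1\in\cS(1-\epsilon,2+\delta)$ there, by \eqref{incl}. All terms produced by $G_{\rm far}$ lie in $\cX^1$. Hence $h=G(V\one_\cZ W_0)-W_0$ modulo $\cX^1$. If $y_j=0$, this operation and those of Steps 2 and 3 on the zone commute with rotations, and $\alpha Y$ is radial. So the second component remains radial at each step.
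\end{proof}

\begin{proof}[Proof of Theorem \ref{th_laplace}]
Take $L_*$ large, and $\beta_0$ so small that the direction $\omega$ lies outside the zones. The expansion follows from Proposition \ref{prop_exp}(ii) and Lemma \ref{lem_sol}. On the rays contained in $\{t=0\}$ we have $\fm_\sigma p=|x|$, so the spatial decay follows from admissibility.
\end{proof}

\section{Nonexistence of multi-solitons in both time directions}

We argue by contradiction. Let $u$ be a multi-soliton at $+\infty$ with $N\ge2$ \emph{outgoing} solitons, and a multi-soliton at $-\infty$ with some \emph{incoming} solitons. Define $\vartheta_*>0$ by $\cosh\vartheta_*=\max\ps{n_j}{n_l}$, the maximum being taken over outgoing solitons. We assume that it is attained with $j=1$, and we put the origin on the axis of $Q_1$.

The function $u(-X)$ is a multi-soliton at $+\infty$ whose velocities are the incoming ones. We apply Sections 3 and 4 to $u$ and to $u(-X)$, with one list $(n_j)$ containing all incoming and outgoing velocities. The lines of Section 3 and their images under $X\mapsto-X$ cover space-time outside a bounded set. We use the classes $\cS$ and $\cX$ in both half-spaces, and $W$ denotes the remainder in each of them.

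\subsection{Test functions}

Fix an outgoing soliton $Q_j$, with coordinates $(s,y)$, and let $r=|y-y_j|$. Fix $\vartheta_0\in\{\operatorname{arcsinh}\nu,\vartheta_*\}$. For
\[
z=\vartheta+i\eta,\qquad|\vartheta-\vartheta_0|\text{ small},\qquad0\le\eta\le\pi/2,
\]
put $\lambda=\sinh z$ and $\kappa=\cosh z$. Then $\kappa\neq0$ lies in the closed first quadrant. Given a real spherical harmonic $\Upsilon$ of degree $\ell$, define
\begin{equation}\label{ode}
\psi_z=e^{\lambda s}\frac{f(r)}r\,\Upsilon\Big(\frac{y-y_j}r\Big),\qquad f''=(\kappa^2+U)f,\qquad U=\frac{\ell(\ell+1)}{r^2}-V(r).
\end{equation}
We use two solutions, both entire in $z$. The \emph{regular} one satisfies $f\sim r^{\ell+1}$ at $0$. The \emph{singular} one has $\ell=0$, $\Upsilon=1$, $f(0)=1$ and $f'(0)=0$. In both cases
\begin{equation}\label{eq_psi}
(\Box+1-V_j)\psi_z=4\pi f(0)e^{\lambda s}\delta(y-y_j).
\end{equation}

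On $\re r\ge R_0$, the function $U$ is holomorphic and $\mathrm O(|r|^{-2})$. There we have the solutions $f_\pm=e^{\pm\kappa r}m_\pm$ given by the Volterra equations
\[
m_+(r)=1+\int_r^{r+i\infty}\frac{e^{2\kappa(r'-r)}-1}{2\kappa}\,Um_+\,dr',\qquad
m_-(r)=1+\int_r^{r+\infty}\frac{1-e^{-2\kappa(r'-r)}}{2\kappa}\,Um_-\,dr' .
\]
The functions $m_\pm$ are bounded and holomorphic in $r$. They are holomorphic in $z$ and continuous up to $\eta=0$ and $\eta=\pi/2$. We have $m_-=1+\mathrm O(1/|r|)$ everywhere, and $m_+=1+\mathrm O(1/|r|)$ for $\im r\ge0$. So the Wronskian of $f_-$ and $f_+$ is $2\kappa$. For real $\kappa$, as $\im r\to-\infty$ with $\re r$ bounded,
\begin{equation}\label{lower}
f_+=e^{\kappa r}+Ce^{-\kappa r}+\mathrm O(1/|r|),
\end{equation}
the coefficient of $e^{\kappa r}$ being fixed by the Wronskian. We write
\[
f=c_+f_++c_-f_-,\qquad\psi_z=\psi_z^++\psi_z^- .
\]
On the cores of $\pm\cZ_j$ we do not split, and set $\psi_z^+=\psi_z$, $\psi_z^-=0$.

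For real $\kappa>1$, $f$ and $f_-$ are real, so $c_+$ is real. For the regular solution with $\ell\ge1$ we have $c_+\ne0$, since $\cH$ has no non-radial eigenfunction with a negative eigenvalue. The following lemma is proved in the appendix.

\begin{Lem}\label{lem_ode}
Let $\kappa>1$. For infinitely many $\ell$, the coefficient $c_-$ of the regular solution is not real.
\end{Lem}

We now fix the parameters, for all $j$ and both values of $\vartheta_0$. We take $L_*$ so large that $|r\psi_z|\lesssim e^{(L_*-2)p}$ on all lines. We take $\beta_0$ so small that $\beta_0\cosh\vartheta_0<\frac18\min(c_1,\sinh\vartheta_0)$. None of the parameters depends on $\ell$.

\subsection{Continuation of the no-radiation identity}

Consider a function $g$ on $\RR^{1+3}$ such that on each line, for $p\ge p_0$,
\begin{equation}\label{suitable}
Jg=h_\sigma(p)+O_{L_*-1},\qquad|h_\sigma(p)|\lesssim|p|^Ce^{-\phi_\sigma\re p}.
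\end{equation}
Here $p_0$ is large, $h_\sigma$ is holomorphic and satisfies this bound on $\re p\ge p_0$, $\phi_\sigma\ge0$ on all lines, and $\phi_\sigma\ge\max(c,3\fm_\sigma)$ on rays. By Proposition \ref{prop_exp}, every cubic monomial in $W$ and the solitons has this form. What follows applies as well if there is an integrable factor depending on $y$ on the cores, and to measures carried by a single axis.

Let $\varpi(s)$ be smooth and equal to $|s|$ for $|s|\ge1$. When $\eta=\pi/2$, the function $\psi_z$ is an oscillating wave, and we set
\[
\cI_z[g]=\lim_{\varsigma\to0^+}\int\psi_z\,e^{-\varsigma\varpi(s)}g\,dX .
\]
For a line with direction $\omega=(\omega_s,\omega_y)$, put $\Phi_\pm(z)=\omega_s\sinh z\pm|\omega_y|\cosh z$.

\begin{Lem}\label{lem_I}
The limit exists, and extends continuously to a function which is holomorphic for $0<\eta<\pi/2$. As $\eta\to0$,
\begin{equation}\label{vertical}
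\cI_z[g]=\sum_\pm\int_{|\Phi_\pm'(\vartheta_0)|\ge c}d\sigma\int\psi_z^\pm\,h_\sigma\,dp+\mathrm O(1).
\end{equation}
The inner integral is taken over $p=p_0+i\xi$, with $\xi$ going from $0$ to infinity with the sign of $\Phi_\pm'(\vartheta_0)$. On this half-line, $|\psi_z^\pm|\lesssim e^{-c\eta|\xi|}/|r|$. The terms with $\Phi_\pm(\vartheta_0)\le\phi_\sigma-c$ may be omitted from \eqref{vertical}. This is the case for all lines of $-\cZ_j$.
\end{Lem}

\begin{proof}
The region $p\le p_0$ and the remainder in \eqref{suitable} contribute bounded holomorphic functions of $z$. On each line, $r^2=(A+|\omega_y|p)^2+I^2$. Hence $re^{-p\Phi_\pm(z)}\psi_z^\pm$ is bounded and holomorphic on $\re p\ge p_0$. Each function $\Phi=\Phi_\pm$ satisfies
\[
\Phi(z)=\Phi(\vartheta)\cos\eta+i\Phi'(\vartheta)\sin\eta,\qquad\Phi'^2-\Phi^2=\ps\omega\omega .
\]

If $|\Phi'(\vartheta_0)|$ is small, the line is a ray and $|\Phi(\vartheta_0)|\le\fm_\sigma+|\Phi'(\vartheta_0)|\le\phi_\sigma-c$. The integral over real $p$ then converges uniformly for all $\eta$.

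On the other lines we rotate the contour to the vertical half-line, at $\eta=\pi/2$. On zones we do so before letting $\varsigma\to0$. On rays the factor $e^{-\varsigma\varpi}$ can be removed first, by absolute convergence. The vertical integral converges for all $\eta>0$ and gives the extension.

If $\Phi(\vartheta_0)\le\phi_\sigma-c$, we can rotate back for $\eta<\pi/2$, so the term is bounded as $\eta\to0$. On $-\cZ_j$ we have $\Phi_\pm(\vartheta_0)\le-\sinh\vartheta_0+\beta_0\cosh\vartheta_0<0$.
\end{proof}

To estimate \eqref{vertical}, we note that if $g\in\cS(a,b+2)$ with $0\le b<1$, then
\begin{equation}\label{hbound}
\int|h_\sigma(p_0+i\xi)|\,d\sigma\lesssim\tau^{1-a-b},\qquad\tau=1+|\xi| .
\end{equation}
The factor $1/|r|$ is $\mathrm O(1/\tau)$ outside $\pm\cZ_j$. It is $\mathrm O(1/\Lambda)$ on the fan of $\cZ_j$, and integrable on its core.

The function $w=u-Q_j$ satisfies $(\Box+1-V_j)w=3Q_jw^2+w^3$ on all of $\RR^{1+3}$. The absence of radiation takes the following form.

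\begin{Lem}\label{lem_id}
For $0<\eta\le\pi/2$,
\[
\cI_z[3Q_jw^2+w^3]=4\pi f(0)\int_\RR e^{\lambda s}w(s,y_j)\,ds ,
\]
where the last integral is regularized and continued in the same way as $\cI_z$.
\end{Lem}

\begin{proof}
By the reflection principle, it is enough to take $\eta=\pi/2$. Then $\lambda=i\cosh\vartheta$, and $f$ is bounded on $\RR_+$. We pair the equation of $w$ with $\psi_ze^{-\varsigma\varpi}$ and use \eqref{eq_psi}. Lemma \ref{lem_point} justifies the integration by parts. The difference between the two regularized sides is
\[
\int\big(\varsigma^2\varpi'^2-\varsigma\varpi''-2\lambda\varsigma\varpi'\big)e^{\lambda s-\varsigma\varpi}M(s)\,ds,\qquad M(s)=\int w\,\frac fr\,\Upsilon\,dy .
\]
By Lemma \ref{lem_point}, $M$ is bounded and has limits at $\pm\infty$: solitons with velocity $n_j$ contribute constants, and the others contribute $\mathrm O(1/|s|)$. Since $\lambda\ne0$, the difference tends to $0$ with $\varsigma$.
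\end{proof}

\subsection{Control of the unstable modes}

\begin{proposition}\label{prop_unst}
The assumption of Proposition \ref{prop_exp}\emph{(iii)} holds in both time directions.
\end{proposition}

\begin{proof}
By symmetry, it suffices to consider an outgoing soliton $Q_j$. We use the singular solution with $\sinh\vartheta_0=\nu$, and put $g=3Q_jw^2+w^3$.

Outside $\pm\cZ_j$ we have $g\in\cS(-\epsilon,3-\epsilon)$. By \eqref{hbound}, these lines contribute $\mathrm O(\eta^{-\epsilon})$ to \eqref{vertical}.

On $\cZ_j$, the function $w$ is $O_{c_1}$ and belongs to $\cS_{\nu-c_1/2}(1-\epsilon,0)$, by Proposition \ref{prop_exp}(i). Hence $g\in\cS_{\nu+c_1/2}(2-\epsilon,1)$. We split the distributions representing $g$ by a cut-off between $\nu+c_1/4$ and $\nu+c_1/3$. The lower part contributes $\mathrm O(\eta^{-\epsilon})$, again by \eqref{hbound}. The upper part can be omitted, since $\Phi_\pm(\vartheta_0)\le\nu+c_1/8$ on $\cZ_j$.

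Let $\mu$ represent $w$ on the future half of the axis. It differs from $\mu^j$ by an element of $B^1$. The past half contributes a bounded term, so Lemma \ref{lem_id} gives
\[
\int\frac{\mu(d\phi)}{\phi-\lambda}=\mathrm O\big((\im\lambda)^{-\epsilon}\big)\qquad\text{for }\lambda\text{ near }\nu,\ \im\lambda>0 .
\]
A primitive of the left-hand side is therefore $C^{1-\epsilon}$ up to the real axis. Since $\mu$ is real, we can take imaginary parts, and $\mu$ is the derivative of a $C^{1-\epsilon}$ function near $\nu$. After cutting off $\mu$ near $\nu$, we have
\[
\|P_\tau\mu\|_{L^\infty}\lesssim\tau^\epsilon,\qquad\|(\phi-\nu)P_\tau\mu\|_{L^1}\lesssim\tau^{-1+\epsilon}.
\]
The second bound follows from Proposition \ref{prop_exp}(ii) by commuting $\phi$ with $P_\tau$. Splitting at $|\phi-\nu|=\tau^{-1/2}$, we get $\|P_\tau\mu\|_{L^1}\lesssim\tau^{-1/2+\epsilon}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{th_main}}

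We now take $j=1$, $\vartheta_0=\vartheta_*$, and the regular solution with $\ell\ge1$. We extract the logarithmic singularity
\[
\res[g]=\lim_{\eta\to0}\frac{\cI_{\vartheta_*+i\eta}[g]}{\log(1/\eta)} .
\]

\smallskip
\emph{Step 1: reduction of the other solitons to their axes.} Let $l$ run over the incoming and outgoing solitons whose velocity is not $n_1$. Let $\chi_l$ be a smooth function which vanishes near the origin and is homogeneous of degree $0$ for large $|X|$. For large $|X|$, we take it equal to $1$ on a conic neighborhood of the zone of $Q_l$ (past or future), and we take it supported in a slightly larger cone.

We have $(\Box+1)K_l=4\pi q\iota_l\,\delta_l$, where $\delta_l$ is the arclength measure on the axis of $Q_l$. The proof of Lemma \ref{lem_id} applies without change to $w-\sum_l\chi_l(Q_l-K_l)$. Since $f(0)=0$, it gives
\begin{equation}\label{final_id}
4\pi q\sum_l\iota_l\,\cI_z[\chi_l\delta_l]+\cI_z[g_{\rm ex}]+\cI_z[g_{\rm rem}]=0,
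\end{equation}
where, with $w_0=w-W$,
\begin{align*}
g_{\rm ex}&=3Q_1w_0^2+w_0^3-\sum_l\chi_lQ_l^3-\sum_l[\Box,\chi_l](Q_l-K_l),\\
g_{\rm rem}&=3Q_1(w^2-w_0^2)+w^3-w_0^3+V_1\sum_l\chi_l(Q_l-K_l).
\end{align*}
By Lemma \ref{lem_I}, we can ignore the zone $-\cZ_1$.

\smallskip
\emph{Step 2: $\res[g_{\rm rem}]=0$.} We show that $\cI_z[g_{\rm rem}]$ is bounded. The last sum lies in $\cS(2,3)$, up to the integrable factors $1/|y-y_l|$ on the cores, so it is harmless.

Every other monomial contains a factor $W$, and $W\in\cX^{1/2}$ by Proposition \ref{prop_unst}. By \eqref{incl}, these monomials lie in $\cS(\frac12-\epsilon,\frac52+\delta)$. Outside $\cZ_1$, the integrand in $\xi$ of \eqref{vertical} is thus $\mathrm O(\tau^{-1-\delta})$.

On $\cZ_1$, let $W_{\rm rad}$ be the radial component of $W$. Then $w-W_{\rm rad}\in\cS(1-\epsilon,0)$. The term $3Q_1W_{\rm rad}^2+W_{\rm rad}^3$ contributes nothing, because $\Upsilon$ has mean zero. Each remaining monomial has one factor in $\cS(1-\epsilon,0)$, one in $\cX^{1/2}$ and one in $\cX^0$. So it lies in $\cS(\frac32-\epsilon,\frac32+\delta)$. Taking the factor $1/|r|$ into account, \eqref{hbound} gives $\mathrm O(\tau^{-1-\delta})$ again.

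\smallskip
\emph{Step 3: $\res[g_{\rm ex}]=0$.} The function $Jg_{\rm ex}$ is itself holomorphic in $p$, and we take it as $h_\sigma$. On the vertical line, $h_\sigma/r=\mathrm O(1/|p|)$ uniformly on fans and rays; this is where we use that $Q_l^3$ has been removed from its zone. On the cores $h_\sigma/r=\mathrm O(|p|^{-2})$, up to an integrable factor. By dominated convergence, it suffices to treat one line at a time.

On a given line, we can replace $z$ by $\vartheta_*$ in the following sense. Fix $\varsigma>0$ small. The range $|\xi|\ge\eta^{\varsigma-1}$ contributes $\mathrm O(1+\varsigma\log(1/\eta))$. For $|\xi|\le\eta^{\varsigma-1}$, the difference $r(\psi_z^\pm-\psi_{\vartheta_*}^\pm)$ tends to $0$ uniformly. This follows from Gr\"onwall's lemma, since for real $\kappa$ the fundamental matrix of \eqref{ode} and its inverse are bounded in vertical strips. The contribution of the line is therefore the logarithmic mean
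\begin{equation}\label{logmean}
\lim_{\Xi\to\infty}\frac1{\log\Xi}\int_{|\xi|\le\Xi}\psi_{\vartheta_*}^\pm h_\sigma\,dp ,
\end{equation}
taken on the vertical half-line.

By Lemma \ref{lem_Q}, $ph_\sigma/r$ is, up to $\mathrm o(1)$, a linear combination of exponentials $e^{-p(v_i+v_k+v_l)(\omega)}$. By \eqref{lower}, $r\psi_{\vartheta_*}^\pm$ is, up to $\mathrm o(1)$, a linear combination of $e^{p\Phi_+(\vartheta_*)}$ and $e^{p\Phi_-(\vartheta_*)}$. So \eqref{logmean} vanishes unless, for some sign and some indices,
\[
\sinh\vartheta_*\,\ps\omega{n_1}=(v_i+v_k+v_l)(\omega)\mp\cosh\vartheta_*\,v_1(\omega).
\]
Both sides are analytic on the connected set of vectors $\omega\in\RR^{1+3}$ not parallel to any velocity. The left-hand side is odd and nonzero, and the right-hand side is even. So this relation holds only for a null set of lines.

\smallskip
\emph{Step 4: the axes.} Write $n_l=(\cosh\vartheta_l,\theta_l\sinh\vartheta_l)$, with $\vartheta_l>0$ and $\theta_l\in\mathbb S^2$. Formula \eqref{logmean} applies to the axis of $Q_l$, with $h_\sigma=1$.

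For an outgoing soliton, $\Phi_\pm=\sinh(z\pm\vartheta_l)$ and the contour goes upward. There $f_\pm=e^{\pm\kappa r}+\mathrm o(1)$ and $r=A+p\sinh\vartheta_l+\mathrm o(1)$, with $A$ real. Only $\Phi_-$ can vanish at $\vartheta_*$. Hence $\res[\chi_l\delta_l]=0$ if $\vartheta_l\ne\vartheta_*$, and
\[
\res[\chi_l\delta_l]=c_-\Gamma_l\,\Upsilon(\theta_l)\qquad\text{if }\vartheta_l=\vartheta_*,
\]
where $\Gamma_l>0$ does not depend on $\ell$ or $\Upsilon$.

For an incoming soliton, $\Phi_\pm=-\sinh(z\mp\vartheta_l)$ and the contour goes downward. Only $\Phi_+$ can vanish at $\vartheta_*$. By \eqref{lower}, $\res[\chi_l\delta_l]$ is a real multiple of $c_+$, so it is real.

Let $\mathcal N$ be the set of outgoing solitons with $\vartheta_l=\vartheta_*$; it is not empty. From \eqref{final_id} we conclude that, for $\kappa=\cosh\vartheta_*$ and every real spherical harmonic $\Upsilon$ of degree $\ell\ge1$,
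\[
c_-\sum_{l\in\mathcal N}\iota_l\Gamma_l\,\Upsilon(\theta_l)\in\RR .
\]
The directions $\theta_l$, $l\in\mathcal N$, are distinct. No two of them are opposite, since the corresponding velocities would satisfy $\ps{n_l}{n_{l'}}=\cosh2\vartheta_*$. Fix $l_0\in\mathcal N$, and let $\Upsilon(\theta)$ be the Legendre polynomial of degree $\ell$ evaluated at $\theta\cdot\theta_{l_0}$. As $\ell\to\infty$, the sum tends to $\iota_{l_0}\Gamma_{l_0}\ne0$. Thus $c_-$ is real for all large $\ell$. This contradicts Lemma \ref{lem_ode} and proves Theorem \ref{th_main}. \qed

\section{Appendix: proof of Lemma \ref{lem_ode}}

We use the Laplace transform method of Martin \cite{Ma} for Yukawa potentials, together with Regge's idea \cite{Re} of taking $\ell$ complex. Here $t$ denotes the Laplace variable.

\smallskip
\emph{Step 1: a necessary condition.} Let $\ell\ge1$ and assume that $c_-$ is real. The function $M=e^{-\kappa r}f/c_+$ satisfies
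\[
M=1+(c_-/c_+)e^{-2\kappa r}+\mathrm O(1/|r|)
\]
for $\im r\ge0$. By conjugation, this holds in the whole half-plane $\re r\ge R_0$. By the Paley-Wiener theorem, $M=\cL\mu$ with $\mu=\delta_0+(c_-/c_+)\delta_{2\kappa}+\varrho$ and $\varrho\in L^2_{\rm loc}([0,\infty))$. The equation $M''+2\kappa M'=UM$ becomes
\[
t(2\kappa-t)\varrho=k*\mu,\qquad k(t)=\zeta t_++\tilde V(t),\qquad\zeta=-\ell(\ell+1).
\]
The function $F=k*\mu$ is continuous. Since $\varrho\in L^2_{\rm loc}$, we must have $F(2\kappa)=0$. On $[0,2\kappa]$ we have $F=\mathrm O(t)$ and
\[
F(t)=k(t)+\int_0^tk(t-t')\frac{F(t')}{t'(2\kappa-t')}\,dt' .
\]
Since $|k(t)|\lesssim t$ and $2\kappa(t-t')\le t(2\kappa-t')$, this is a Volterra equation with bounded kernel for $F/t$. Iterating it, we find $F(2\kappa)=\Sigma(\zeta)$, where
\begin{equation}\label{chains}
\Sigma(\zeta)=\sum_{n\ge0}\int_{0=t_0<t_1<\dots<t_{n+1}=2\kappa}\ \prod_{i=0}^nk(t_{i+1}-t_i)\prod_{i=1}^n\frac{dt_i}{t_i(2\kappa-t_i)}
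\end{equation}
is an entire function of $\zeta$.

Let $\Sigma_0$ be the same sum with $\tilde V$ replaced by $0$. When $V=0$, the equation for $M$ has a solution which is a polynomial in $1/r$ with constant term $1$. The same argument then shows that $\Sigma_0(-\ell(\ell+1))=0$ for every integer $\ell\ge0$. So the entire function
\[
\mathcal D(\ell)=(\Sigma-\Sigma_0)(-\ell(\ell+1))
\]
vanishes at each integer $\ell\ge1$ for which $c_-$ is real.

By Carlson's theorem \cite[Chapter 9]{Bo}, a nonzero entire function of exponential type less than $\pi$ cannot vanish at all large integers. It remains to show that $\mathcal D$ is such a function.

\smallskip
\emph{Step 2: the free steps.} Expand each factor $k$ in \eqref{chains} as a \emph{free step} $\zeta(t_{i+1}-t_i)$ plus a \emph{potential step} $\tilde V(t_{i+1}-t_i)$. The sum over the nonempty runs of free steps from $t'$ to $t$ is $\zeta e_\zeta(t',t)$, where
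\[
\partial_t^2e_\zeta=\frac{\zeta\,e_\zeta}{t(2\kappa-t)},\qquad e_\zeta(t',t')=0,\qquad\partial_te_\zeta(t',t')=1 .
\]
Clearly $|e_\zeta|\le e_{|\zeta|}$. Let $\alpha$ be the measure $dt/\sqrt{t(2\kappa-t)}$ on $[0,2\kappa]$; its total mass is $\pi$. We claim that as $\xi\to+\infty$,
\begin{equation}\label{LG}
\log\frac{e_{\xi^2}(t',t)}{t-t'}=\xi\,\alpha([t',t])+\mathrm o(\xi),\qquad\text{uniformly for }0\le t'<t\le2\kappa .
\end{equation}
By convexity, the left-hand side is nonnegative and increases with the interval. So we may assume that $t-t'$ is bounded below. On $[h,2\kappa-h]$, the Liouville-Green approximation applies. On the two end intervals of length $h$, the iteration series shows that the solution grows by a factor at most $\xi^Ce^{C\xi\sqrt h}$. Letting $h\to0$ proves \eqref{LG}.

\smallskip
\emph{Step 3: the potential steps.} The difference $\Sigma-\Sigma_0$ is the sum over the chains with at least one potential step. By \eqref{Vtilde}, each such step has length at least $2$, so there are at most $\kappa$ of them. The weights $1/(t_i(2\kappa-t_i))$ at their endpoints are either bounded, or compensated by the factor $t-t'$ of the first or last run.

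A subset of $[0,2\kappa]$ of length $L$ has $\alpha$-measure at least $2\arcsin(L/2\kappa)$. Let $|\zeta|=\xi^2$. By \eqref{LG}, the chains whose potential steps have total length at least $L$ contribute at most
\begin{equation}\label{chainbound}
\exp\Big(\xi\big(\pi-2\arcsin(L/2\kappa)\big)+\mathrm o(\xi)\Big).
\end{equation}
With $L=2$, this shows that $\mathcal D$ has exponential type less than $\pi$.

Finally, let $\zeta=\xi^2>0$. By \eqref{Vtilde}, the chains with a single potential step, of length less than $4$, contribute positively. Take this step close to $[\kappa-1,\kappa+1]$, which is possible since $\kappa>1$. By \eqref{LG}, the sum of these chains is at least
\[
\exp\Big(\xi\big(\pi-2\arcsin(1/\kappa)\big)-\mathrm o(\xi)\Big).
\]
The other chains are absent if $\kappa\le2$. If $\kappa>2$, they are bounded by \eqref{chainbound} with $L=4$, which is exponentially smaller. Hence $\Sigma-\Sigma_0>0$ for large $\zeta>0$, and $\mathcal D\not\equiv0$. \qed

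\end{document}
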